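\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\Sq}{\mathfrak S}
\newcommand{\s}{\mathfrak s}
\newcommand{\g}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\tc}{\tilde\chi}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[Variation along hybrid curves]{Variation-norm estimates for the bilinear Hilbert transform along hybrid curves: the full range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
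\begin{abstract}
We prove that, for every $\rho>2$, the $\rho$-variation of the truncated bilinear Hilbert transform along $at+bt^\al$ maps $L^p\times L^q$ into $L^r$ whenever $1<p,q<\infty$ and $\frac1r=\frac1p+\frac1q$. There are exactly two exceptions, and in both the transform itself is unbounded: $a=-1$ with $r\le1$, and the odd parabola $at+bt|t|$ with $ab(1+a)\ne0$. We also find the exact range for sums of finitely many powers. In particular, the maximal truncations are bounded and the principal values exist almost everywhere.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
The bilinear Hilbert transform along a curve $\g$ is
\[
H_\g(f,g)(x):=\mathrm{p.v.}\int_\R F_x(t)\,\frac{dt}t,\qquad F_x(t):=f(x-t)\,g(x+\g(t)).
\]
We study it from $L^p\times L^q$ to $L^r$, where
\begin{equation}\label{exp}
1<p,q<\infty,\qquad \tfrac1r=\tfrac1p+\tfrac1q .
\end{equation}
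The known results fall into three groups.
\begin{itemize}
\item \emph{Zero curvature.} Lacey and Thiele \cite{LT} treated lines for $r>\frac23$. The range $r>\frac12$ was reached recently for $\g(t)=t$, see Alves--Grafakos \cite{AG1} and Cao--Yang--Yuan--Zhao \cite{CYYZ}, and then for all nondegenerate slopes \cite{AG2}.
\item \emph{Non-zero curvature.} Monomials, non-flat curves and polynomials without linear term were treated by Li \cite{Li}, Lie \cite{Lie15} and Li--Xiao \cite{LX}.
\item \emph{Hybrid curves.} Gaitan and Lie \cite{GL} treated $at+bt^\al$ for $a\neq-1$, $\al\ne1,2$ and $r>\frac23$. Lie \cite{Lie26} added $\al=2$, and by \cite{Eq} the curve $at+bt^2$ obeys the same bounds as its tangent.
\end{itemize}

Bounds for $H_\g$ do not show that the principal value exists for general $f\in L^p$, $g\in L^q$. A quantitative form of this existence is a variation-norm estimate. Fix $2<\rho<\infty$ and set
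\[
\V[F]:=\sup_{0<\ep_0<\dots<\ep_n}\Big(\sum_{i=1}^n\Big|\int_{\ep_{i-1}<|t|<\ep_i}F(t)\frac{dt}t\Big|^\rho\Big)^{1/\rho},\qquad V_\g(f,g)(x):=\V[F_x].
\]
For the linear Hilbert transform such estimates go back to \cite{CJRW}. Zeng and Fan \cite{ZF} proved them for the classical bilinear Hilbert transform when $r>\frac23$. Bilinear averages are treated in \cite{BD}, and the triangular Hilbert transform on $L^3\times L^3$ in \cite{OA}. We are not aware of an earlier bound for $V_\g$ along a nonlinear curve.

\subsection{A brief outlook}
We first bound $V_\g$ for lines of arbitrary slope in the range \eqref{exp}. The long variation rests on the local estimate of \cite{AG2} and a Rademacher--Menshov chaining argument. The short variation needs a square function estimate below $r=\frac23$, proved in Section \ref{Pro}. Its proof combines the telescoping of \cite{Ko,DKST} with the removal of dense rectangles at increasing thresholds, an idea adapted from \cite{AG1} and from the graph decompositions of \cite{AFKLM}. Shifted kernels enter as in \cite{BD}.

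We then compare each end of $\g$ with a model curve: a line or, at a quadratic resonance, a curve straightened by Lie's exponential change of variables \cite{Lie26}. A reference curve of this kind, and a reduction to diagonal sums of one operator, appear in \cite{Eq} for $H_{at+bt^2}$. The difference between curve and model is controlled by a single smoothing inequality. It refines a Cauchy--Schwarz argument of Bourgain \cite{Bo} and Li \cite{Li} and, as in \cite{Ch}, is governed by web curvature.

\subsection{Main results}
Below, $[t]^\al$ stands for either $|t|^\al$ or $\operatorname{sgn}(t)|t|^\al$.

\begin{theorem}\label{main1}
Let $\g(t)=at+b[t]^\al$ with $a,b\in\R$ and $\al\in(0,\infty)\setminus\{1\}$. Assume \eqref{exp} and $\rho>2$. Then
\begin{equation}\label{main}
\|V_\g(f,g)\|_r\lesssim\|f\|_p\|g\|_q,
\end{equation}
with a constant independent of $b$, except in the following cases:
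\begin{itemize}
\item[(a)] $a=-1$ and $r\le1$;
\item[(b)] $\g(t)=at+bt|t|$ with $ab(1+a)\neq0$.
\end{itemize}
In these cases even $H_\g$ is unbounded from $L^p\times L^q$ to $L^r$.
\end{theorem}

More generally, let $\g(t)=at+\sum_{k=1}^db_k[t]^{\al_k}$, with $b_k\ne0$ and distinct $\al_k\in(0,\infty)\setminus\{1\}$. Because of (b) we impose a parity condition, which every polynomial satisfies:
\begin{equation}\label{par}
\text{if $a\ne0,-1$ and $\min_k\al_k=2$, then $[t]^{\al_k}=t^{\al_k}$ whenever $\al_k\in\Z$.}
\end{equation}
Call $\g$ \emph{degenerate} if $\g(t)/t\to-1$ as $t\to0$ or as $|t|\to\infty$. Otherwise, let $\varkappa\ge0$ be the largest order of a zero of $1+\g'$ in $\R\setminus\{0\}$.

\begin{theorem}\label{main2}
Assume \eqref{exp}, \eqref{par} and $\rho>2$. The following are equivalent:
\begin{itemize}
\item[(i)] $H_\g$ is bounded from $L^p\times L^q$ to $L^r$;
\item[(ii)] the variational estimate \eqref{main} holds;
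\item[(iii)] $r>1$ if $\g$ is degenerate, and $r\ge\frac{\varkappa}{\varkappa+1}$ if it is not.
\end{itemize}
\end{theorem}

\begin{remark}[\textsf{Consequences}]
Whenever \eqref{main} holds, the maximal truncation of $H_\g$ is bounded and the principal value exists a.e.\ for all $f\in L^p$, $g\in L^q$. Descartes' rule of signs gives $\varkappa\le d$. Thus for nondegenerate curves we obtain the range $r>\frac d{d+1}$ stated for $H_\g$ in \cite{GL}, and also its endpoint when $d\ge2$.
\end{remark}

\begin{remark}[\textsf{Scope}]
The restriction $\rho>2$ is already present in the linear theory. We do not treat jump inequalities at $\rho=2$, the exponents $p,q\in\{1,\infty\}$, uniformity in $a$, or the bilinear maximal averages.
\end{remark}

\noindent\textbf{Notation.} $M$ is the uncentered maximal function and $M_su=(M|u|^s)^{1/s}$. We write $\langle u\rangle_I$ for an average and $\tc_I=(1+\operatorname{dist}(\cdot,I)/|I|)^{-1}$. The \emph{spectrum} of $u$ is the support of $\hat u$. The operators $\Delta_k$ and $S_k=\sum_{l\le k}\Delta_l$ are smooth Littlewood--Paley projections, and $V^\rho$ is the $\rho$-variation of a sequence or function. The constants $c>0$ (small) and $C,N$ (large) may change from line to line. By limiting arguments we keep the truncation parameters in a compact subset of $(0,\infty)$ and take $f,g$ in convenient dense classes. \emph{Interpolation} means the bilinear Marcinkiewicz theorem, applied after linearization.

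\section{Prologue: a square function for sparse kernels}\label{Pro}

In this section and the next, $\al$ and $\be$ denote densities.

Fix $m\ge1$, and let each of $x,y,z$ range over a dyadic interval of length one. A \emph{system} is a family $\mathbf S=(S_k)_{k\in\Z}$ of sets of pairs $(x,y)$, empty except for finitely many $k\le0$, such that each pair lies in $S_k$ for an interval of values of $k$. Put $S=\bigcup S_k$. We call $S(\cdot,y)$ a column and $S(x,\cdot)$ a row. For $\al,v\in(0,1]$, the system has \emph{type} $(\al,v)$ if, for every dyadic $I$ of length $2^k\le1$:
\begin{itemize}
\item[(T1)] each column of $\bigcup_{l\le k}S_l$ has density at most $\al$ in $I$;
\item[(T2)] if $I$ meets the $x$-projection of $S_k$, then the $x$-projection of $S$ has density at most $\al/v$ in $I$.
\end{itemize}
Subsystems inherit the type, and (T2) is automatic for $v=\al$.

Let $\mathbf S'$ be a system of pairs $(z,y)$. Fix $|F|,|G|\le1$ and put $F_k=F1_{S_k}$, $G_k=G1_{S'_k}$. With $J_k(u)$ the dyadic interval of length $2^k$ containing $u$, define
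\begin{gather*}
e^k_J(x,z):=\big|\langle F_k(x,\cdot)G_k(z,\cdot)\rangle_J\big|^2,\\
\Sq(x,z)^2:=\sum_k\Big(2^{-m}\sum_{J\subset J_k(x+z),\ |J|=2^{k-m}}e_J^k-e^k_{J_k(x+z)}\Big).
\end{gather*}
Each term is a variance. Hence $\Sq$ is subadditive in $(F_k)$ and in $(G_k)$.

\begin{proposition}\label{sq}
We always have
\begin{equation}\label{crude}
\|\Sq\|_2^2\lesssim m\min(|S|,|S'|)^{1/2}.
\end{equation}
If $\mathbf S,\mathbf S'$ obey {\rm(T1)} with $\al,\be$, and $0<\delta\le\min(\al\be,2^{-m})$, then for every $\ep>0$
\begin{equation}\label{sqmain}
\|\Sq\|_1\lesssim_\ep2^{m/2}\delta^{-\ep}\al\be .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1: An $L^2$ estimate.} Let $0\le\tau\le2^{-m}$. Call $\mathbf S$ \emph{$v$-spread} if
\begin{equation}\label{spread}
|S_k\cap(A\times B)|\le v|A||B|+\tau4^k
\end{equation}
for all $k$ and all measurable $A\times B$ inside a dyadic square of side $2^k$. Suppose that $\mathbf S,\mathbf S'$ are $v$- and $w$-spread. Suppose also that the columns of $S_k,S'_k$ have densities at most $\al,\be$ in dyadic intervals of length $2^k$, and their rows at most $\al',\be'$ in those of length $2^{k-m}$. If these six parameters are at most $1$, we claim that
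\begin{equation}\label{L2}
\|\Sq\|_2^2\lesssim m\big(w\be\al'|S|+v\al\be'|S'|\big)+m(2^m\tau)^{1/2}.
\end{equation}

Take a Schwartz function $\omega\ge1_{[-1,1]}$ with compact spectrum, and let $\omega_J=\omega((\cdot-c_J)/|J|)$, where $c_J$ is the center of $J$. Let $J^*$ be the $m$-th ancestor of $J$, let $W_J=2^{-m}\omega_{J^*}-\omega_J$, and set
\[
B(k,l):=\sum_{|J|=2^l}\iint2^{-m}\omega_{J^*}(x+z)\,e_J^k\,dx\,dz .
\]
Majorizing $1_J(x+z)$ by $\omega_J(x+z)$ and shifting an index gives
\begin{equation}\label{tel}
\|\Sq\|_2^2\le\sum_l\sum_{k=l+1}^{l+m}\big(B(k,l)-B(k-1,l)\big)+\sum_k\sum_{|J|=2^k}\iint W_J(x+z)\,e_J^k .
\end{equation}
Now $e^k_J$ is the average over $y,y'\in J$ of $F_k(x,y)\bar F_k(x,y')G_k(z,y)\bar G_k(z,y')$. In the first sum we change one factor at a time. Write $\tilde S=S_k\cup S_{k-1}$, and similarly $\tilde S'$. Since $|J^*|\ge2^k$, the coefficient of $|F_k-F_{k-1}|(x,y)$ is
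\[
\lesssim\sup_{|I|=2^k}\frac{\big|\tilde S'\cap\big((\tilde S'(\cdot,y)\cap I)\times(\tilde S(x,\cdot)\cap J)\big)\big|}{|I||J|}\lesssim w\be\al'+2^m\tau,\qquad J=J_l(y).
\]
Moreover $\sum_k\|F_k-F_{k-1}\|_1\le2|S|$. By symmetry, the first sum obeys \eqref{L2}.

For the second sum, view $\Phi_J^k(x)=F_k(x,\cdot)\otimes\bar F_k(x,\cdot)$ as an element of $L^2(J^2)$ with normalized measure. Let $\mathfrak g_n$ be the Gaussian with Fourier transform $e^{-4^n\zeta^2}$, and set
\begin{align*}
N(k,l,n)&:=\sum_{|J|=2^l}|J|\int e^{-4^n\zeta^2}\|\hat\Phi^k_J(\zeta)\|^2\frac{d\zeta}{2\pi}\\
&=\sum_{|J|=2^l}|J|\iint\mathfrak g_n(x-x')\big|\langle F_k(x,\cdot)\bar F_k(x',\cdot)\rangle_J\big|^2dx\,dx'.
\end{align*}
This decreases in $n$ by the first formula and in $l$ by the second. Hence, for $n\geq0$,
\begin{align*}
D_n(F)&:=\sum_k\big(N(k,k,k+n)-N(k,k,k+n+1)\big)\\
&\le\sum_k\big(N(k,k,k+n)-N(k-1,k,k+n)\big)\lesssim(v\al\al'+\tau)|S|,
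\end{align*}
again by changing one factor at a time. For $|J|=2^k$ we have
\[
\frac{|\hat W_J(\zeta)|}{|J|}\lesssim\min(1,2^{m+k}|\zeta|)1_{2^k|\zeta|\lesssim1}\lesssim\sum_{n\ge0}\min(1,2^{m-n})\big(e^{-4^{k+n}\zeta^2}-e^{-4^{k+n+1}\zeta^2}\big).
\]
By Plancherel and Cauchy--Schwarz, the second sum in \eqref{tel} is therefore
$\lesssim m\sup_n(D_n(F)D_n(G))^{1/2}$. The arithmetic--geometric mean inequality gives \eqref{L2}.

For \eqref{crude}, take all six parameters equal to $1$ and $\tau=0$. It suffices to note that the coefficient of $|G_k-G_{k-1}|(z,y)$ is also $\lesssim M[1_S(\cdot,y)](y-z)$, a function with $L^2$ norm $\lesssim|S|^{1/2}$.

\step{Step 2: The induction.} We may assume that $\ep<1$ and that $\delta$ is small in terms of $\ep$. Put
\[
K=\delta^{-\ep},\quad n_0=\lceil1/\ep\rceil,\quad \delta_{n_0}=\delta,\quad\delta_{n-1}=\delta_n^{11},\quad L=\log(1/\delta_0)\approx_\ep\log(1/\delta).
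\]
We show for $0\le n\le n_0$ that, for systems of types $(\al,v)$, $(\be,w)$ with arbitrary $\al,\be$ and with $vw\ge K^{-n}$,
\begin{equation}\label{ind}
\|\Sq\|_1\le KL^{C(n+1)}2^{m/2}\big(\be|S|+\al|S'|\big)+\delta_n .
\end{equation}
Since $|S|\le\al$ and $|S'|\le\be$, the case $n=n_0$, $v=\al$, $w=\be$ gives \eqref{sqmain} with $2\ep$ in place of $\ep$. At stage $n$ we use $\tau=\delta_n^9$.

\step{Step 3: Spread systems.} Suppose first that the systems are $\min(1,K^2v)$- and $\min(1,K^2w)$-spread. This is automatic for $n=0$. Split $S_k$ according to the least dyadic $\al'\ge\tau$ with
\[
\sup_{l\ge k-m}\langle1_S(x,\cdot)\rangle_{J_l(y)}\le\al',
\]
and split $S'_k$ in the same way, with parameter $\be'$. This gives $O(L^2)$ pairs of systems, to each of which \eqref{L2} applies.

Fix such a pair with $\be'$ not minimal, and fix $z$. Suppose that the $k$-th term of $\Sq(x,z)$ is nonzero. Then $J_k(x)$ meets the projection of $S_k$, and $J_k(x)+z$ lies in $\{M[1_{S'}(z,\cdot)]\gtrsim2^{-m}\be'\}$. Apply (T2) to the maximal such intervals $J_k(x)$, and use the weak $(1,1)$ inequality. Integrating in $z$,
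\[
|\{\Sq\neq0\}|\lesssim2^m\frac\al v\frac{|S'|}{\be'} .
\]
The symmetric bound holds if $\al'$ is not minimal. A minimal $\al'$ or $\be'$ contributes only $O(m\tau)$ to \eqref{L2}. We use $\|\Sq\|_1^2\le|\{\Sq\ne0\}|\,\|\Sq\|_2^2$, matching each term of \eqref{L2} with its own support bound, and obtain
\begin{equation}\label{base}
\|\Sq\|_1\le KL^C2^{m/2}\big(\be|S|+\al|S'|\big)+L^C\delta_n^2 .
\end{equation}

\step{Step 4: Removing dense rectangles.} Suppose $K^2v<1$. Go through the scales $k$ in decreasing order. As long as the remaining part of $S_k$ violates \eqref{spread} with $K^2v$ for some $A\times B$, proceed as follows. Discard from $B$ the columns of density at most $K^2v$ in $A$; the violation persists. Let $W$ be the remaining part of $S_k$ in $A\times B$, and remove $W$ from all $S_l$ with $l\le k$.

What is left in the end is a $K^2v$-spread system. The sets $W$ are disjoint. If $W$ was removed at scale $k_W$, then
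\begin{equation}\label{W}
|W|\ge\tau4^{k_W},\qquad |W(\cdot,y)|>K^2v|A|\quad(y\in B).
\end{equation}

For $(x,y)\in W$ and $k\le k_W$, consider the dyadic $I\ni x$ with $2^k\le|I|\le2^{k_W}$. Let $s$ and $d$ be the largest densities of $A$ and of $W(\cdot,y)$ in these intervals, rounded up to powers of two. Both are monotone in $k$, and there are $O(L^2)$ pairs $(s,d)$. Call $(x,y)$ \emph{lost} at the largest $k$ for which $d<Kvs$, and at all smaller $k$.

Fix $y$ and $(s,d)$. The intervals $J_k(x)$ on which a loss first occurs with these values are disjoint and lie in $\{M1_A>s/2\}$. So the lost points in them have measure $\lesssim d|A|/s<Kv|A|<K^{-1}|W(\cdot,y)|$. Consequently the lost points of all the sets $W\cap S_k$ form a subsystem of $\mathbf S$ of measure at most $CL^2K^{-1}|S|\le\frac12|S|$.

The other points of $W\cap S_k$, $k\le k_W$, with given values $(s,d)$ form a system of type $(d,Kv)$ after rescaling by $2^{-k_W}$. We call it a \emph{piece}. For each $y$, let $\mathcal I_y$ consist of the maximal dyadic intervals of length at most $2^{k_W}$ in which $W(\cdot,y)$ has density greater than $d/2$. At scale $k$, the piece interacts with $(z,y)\in S'_k$ only if $y-z\in3I$ for some $I\in\mathcal I_y$ with $|I|\ge2^k$. By (T1), these pairs form a subsystem of $\mathbf S'$ of measure at most
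\[
4\be\int\sum_{I\in\mathcal I_y}|I|\,dy\le8\be|W|/d .
\]
Here $z$ ranges over four dyadic intervals of length $2^{k_W}$. By \eqref{ind} for $n-1$, the piece contributes
\[
\lesssim KL^{Cn}2^{m/2}\be|W|+4^{k_W}\delta_{n-1}.
\]
Moreover $\sum|W|\le|S|$, and $\sum4^{k_W}\delta_{n-1}\le\delta_n^2$ by \eqref{W}.

Repeat this construction on the lost subsystem $O(L)$ times. This splits $\mathbf S$ into pieces, $O(L)$ spread systems, and a remainder of measure at most $\tau$, which is handled by \eqref{crude}. Against each spread system, split $\mathbf S'$ in the same way, and apply \eqref{base} to the spread pairs. The additive errors total at most $L^C\delta_n^2\le\delta_n$. This proves \eqref{ind}.
\end{proof}

\section{The zero curvature case}\label{Flat}

\begin{theorem}\label{flat}
If $\g(t)=at$ with $a\ne0,-1$, then \eqref{main} holds in the range \eqref{exp}.
\end{theorem}

\subsection{Reduction to a local estimate}
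A \emph{tree} is a finite family of dyadic subintervals of a top interval that contains every dyadic interval between a member and the top. A \emph{forest} is a union of trees with disjoint tops. For a tree $\T$, let $V_\T(x)$ be the value of $\V$ on $F_x$ restricted to the union of the annuli $|J|/2<|t|\le|J|$ with $x\in J\in\T$.

\begin{proposition}\label{loc}
Let $\T$ have top $I_0=[0,1)$, and let $|f|\le1_E$, $|g|\le1_{E'}$. Suppose that $E,E'$ have densities at most $\al,\be\in(0,1]$ in every interval containing a member of $\T$. Then, for $\ep>0$ and $P<\infty$,
\[
\|V_\T\|_P\lesssim_P1,\qquad\|V_\T\|_1\lesssim_\ep(\al\be)^{1-\ep}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{flat}]
Choose $\max(\frac1p,\frac1q)<\mu<\min(1,\frac1r)$. By H\"older's inequality, $\|V_\T\|_r\lesssim(\al\be)^\mu$. Given $E,E'$, let $D(J)$ be the supremum of $\langle1_E/|E|+1_{E'}/|E'|\rangle_I$ over $I\supset J$. The $J$ with $2^{-n-1}<D(J)\le2^{-n}$ form a forest whose tops have total length $\lesssim2^n$. Its contribution to $V_\g$ has $L^r$ quasi-norm
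\[
\lesssim2^{n/r}\min(1,2^{-n}|E|)^\mu\min(1,2^{-n}|E'|)^\mu\le|E|^{\frac1p}|E'|^{\frac1q}\,2^{-c|n-\log_2|E||}.
\]
Sum in $n$ and interpolate.
\end{proof}

In proving Proposition \ref{loc} we may assume $E,E'\subset CI_0$. For a kernel $\psi$ we write $\psi_j=2^{-j}\psi(2^{-j}\cdot)$ and
\[
T^n_j(x):=\int F_x(t)\,\psi_j(t-2^jn)\,dt\quad(n\in\R),\qquad T_J:=T_j:=T^0_j\quad(|J|=2^j).
\]
A sequence $(c_J)$ is \emph{Carleson} with constant $C$ if $\sum_{J\subset Q}c_J|J|\le C|Q|$ for all dyadic $Q$. In that case $\sum c_J|J|\inf_Ju\le C\int u$ for $u\ge0$.

\subsection{Two known ingredients}
The first is \cite[Proposition 2.1]{AG2}. There are Schwartz functions $\phi,\psi$ such that $\sum_{n\in\Z}\phi(\cdot-n)=1$, the spectrum of $\psi$ is compact and avoids $0$, $\sum_j\psi_j=\mathrm{p.v.}\frac1t$, and the following holds. Put $\phi_J=\phi((\cdot-c_J)/|J|)$. Under the hypotheses of Proposition \ref{loc},\footnote{In \cite{AG2} the slopes are normalized by dilating $t$ and possibly exchanging $f,g$, and the functions are supported in the top. The latter is arranged by an integer translation and by adding boundedly many ancestors of $I_0$ to $\T$.}
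\begin{equation}\label{AG}
\sum_{J\in\T}\Big|\int\phi_JT_Jh\Big|\lesssim\al\be\log^C\Big(2+\frac1{\al\be}\Big)\qquad\text{for }|h|\le1_{I_0}.
\end{equation}

The second is classical time-frequency analysis. Let $\psi$ be any Schwartz function whose spectrum is compact and avoids $0$. After a finite splitting, the spectrum lies within a small distance $\ep_0$ of some $\lambda\ne0$. A \emph{tile} is a pair $\pi=(J,\eta)$ with $J$ dyadic and $\eta\in\ep_0|J|^{-1}\Z$. Let $f_\pi,g_\pi,h_\pi$ be the suprema of $|\langle f,\varphi\rangle|$, $|\langle g,\varphi\rangle|$, $|\langle h,\varphi\rangle|$ over all $|\varphi|\le|J|^{-1}\tc_J^N$ with spectrum within $C\ep_0/|J|$ of, respectively,
\[
a\eta+\lambda/|J|,\qquad\eta,\qquad(1+a)\eta+\lambda/|J| .
\]
The \emph{tent} with top $Q$ and frequency $\zeta$ consists of the tiles with $J\subset Q$ and $|u|\le C_1$, where $u=|J|(\eta-\zeta)$. Such a tile is \emph{lacunary} for $f$, $g$ or $h$ if $u$ has distance at least $c_1$ from $-\frac\lambda a$, $0$ or $-\frac\lambda{1+a}$, respectively. We take $C_1$ large and $\ep_0\ll c_1\ll1$. Then each tile of a tent is lacunary for at least two of the functions.

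We say that $f$ has \emph{size} at most $\sigma$ on a set of tiles if $f_\pi\le\sigma$ there, and if $\sum|J|f_\pi^2\le\sigma^2|Q|$, where the sum runs over the $f$-lacunary tiles of the set in any one tent with top $Q$. For each of the three functions, the standard size and tree selection lemmas state the following (see \cite{MTT}, \cite[Chapter 6]{MS}, and \cite{DT} for the language of tents).
\begin{itemize}
\item The size of $f$ on a set of tiles is $\lesssim\sup_\pi\inf_JMf$.
\item Among the tiles with $J\subset Q$, one can remove tents with tops of total length $\lesssim\sigma^{-2}\|f\tc_Q\|_2^2$ so that $f$ has size at most $\sigma$ on the rest.
\end{itemize}
We use the second statement for all dyadic $\sigma$ below the bound in the first, and assign each tile to one tent with $\sigma$ as large as possible. We call this $\sigma$ the \emph{level} of the tile. The size on the tiles of level $\sigma$ is $\lesssim\sigma$, and unassigned tiles have coefficient zero. The same can be done for $f$ and $g$ jointly.

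Decompose $g$ smoothly into frequency intervals of length $\approx\ep_02^{-j}$. This gives $T_j^n=\sum_\eta T^n_{j,\eta}$, where $T^n_{j,\eta}$ has spectrum near the third frequency above, and
\begin{equation}\label{pt}
|T^n_{j,\eta}|\lesssim\tc_J^{-2N}f_{\pi'}g_{\pi''}\qquad(|J|=2^j).
\end{equation}
Here $\pi',\pi''$ are the translates of $\pi=(J,\eta)$ by $-\lfloor n\rfloor|J|$ and $\lfloor an\rfloor|J|$. Multiply by a weight comparable to $\tc_J^{2N+2}$ with small spectrum, and interpolate between $L^2$ orthogonality and the triangle inequality in $L^\infty$. For $2<P<\infty$ this gives
\begin{equation}\label{HY}
\|\tc_J^{2N+2}T^n_j\|_P\lesssim|J|^{1/P}b_J^n,\qquad b_J^n:=\|(f_{\pi'}g_{\pi''})_\eta\|_{\ell^{P'}} .
\end{equation}

\begin{lemma}\label{shift}
For $|f|,|g|\le1$, the sequence $((b_J^n)^2)$ is Carleson with constant $\lesssim1+|n|$. Consequently, for all $P<\infty$,
\[
\Big\|\Big(\sum_{j\le0}|T_j^n|^2\Big)^{1/2}\Big\|_{L^P(I_0)}\lesssim(1+|n|)^{1/2}.
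\]
\end{lemma}

\begin{proof}
For fixed $J$, orthogonality gives $\sum_\eta(f_{\pi'}^2+g_{\pi''}^2)\lesssim1$. Thus $b_J^n\lesssim1$ and, by H\"older's inequality,
\[
(b_J^n)^2\lesssim\sum_\eta\min(f_{\pi'},g_{\pi''})^2\max(f_{\pi'},g_{\pi''})^{4/P}.
\]
When summing over $J\subset Q$, we may discard the $O(\log(2+|n|))$ largest scales. Then $\pi',\pi''$ lie over $3Q$. Give $\pi$ the larger of the $f$-level of $\pi'$ and the $g$-level of $\pi''$. If one of $\pi',\pi''$ ranges over a tent, the other ranges over $O(1+|n|)$ translates of it, and either $\pi'$ is $f$-lacunary or $\pi''$ is $g$-lacunary. So level $\sigma$ contributes $\lesssim(1+|n|)\sigma^{4/P}|Q|$, which is summable. The last assertion follows by duality from \eqref{HY}, used with a larger exponent.
\end{proof}

\subsection{The short variation}
Let $\s_j(x)$ be the $\rho$-variation on $[-2^j,2^j]$ of a primitive of $2^{-j}(F_x-\langle F_x\rangle_{[-2^j,2^j]})$. For $x\in I_0$, let $2^{k(x)}$ be the length of the smallest member of $\T$ containing $x$, and put $\s=(\sum_{j\ge k(x)}\s_j^\rho)^{1/\rho}$.

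\begin{lemma}\label{short}
On $I_0$ we have $\|\s\|_P\lesssim_P1$ and $\|\s\|_1\lesssim_\ep(\al\be)^{1-\ep}$.
\end{lemma}

\begin{proof}
The terms $j>0$ are harmless, since $\s_j\lesssim2^{-j}\|F_x\|_1$ and $\iint|F_x|\lesssim\al\be$.

For the first bound, write $F_x=\sum_{m\in\Z}\Delta_{m-j}F_x$ in the variable $t$. Let $m\ge0$. At $t=2^{j-m}n$, the corresponding primitive is $2^{-m}T^n_{j-m}$ for a suitable $\psi$. It is $O(2^{-m})$, and its $2$-variation is
\[
\lesssim2^{-m}\Big(\int_{|n|\le2^m}|T^n_{j-m}|^2+|\partial_nT^n_{j-m}|^2\,dn\Big)^{1/2}.
\]
By Lemma \ref{shift}, this is $O(1)$ in $L^P(\ell^2_j)$. Hence the $\rho$-variation is $O(2^{-m(1-2/\rho)})$ in $L^P(\ell^\rho_j)$. For $m<0$ the contribution to $\s_j$ is controlled by the oscillation of $\Delta_{m-j}F_x$ on $[-2^j,2^j]$, hence by $\int_{|n|\le2^m}|T^n_{j-m}|\,dn$ for another $\psi$. This is $O(2^m)$ in $L^P(\ell^2_j)$; for $i>0$ use $|T^n_i|\lesssim2^{-i}$. Now sum in $m$.

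For the second bound, write $X$ for the spatial variable, and substitute $X=ax-z$, $u=x+z$, $t=y-u$. Then
\[
F_X(t)=f\big((1+a)x-y\big)\,g\big(ay-(1+a)z\big)=:F(x,y)\,G(z,y).
\]
Fix $X$. For half of the $u\in[0,4)$ we have $[u-2^j,u+2^j]\subset J_{j+2}(u)$. For these $u$, expand in the Haar basis of $J_{j+2}(u)$. The normalized primitive of the $m$-th generation has $2$-variation at most $C2^{-m/2}$ times the normalized $L^2$ norm of that generation. Averaging in $u$ and using Minkowski's inequality, we see that the terms $j\le0$ contribute
\[
\lesssim\sum_{m\ge1}2^{-m/2}\|\Sq_m\|_1
\]
to $\|\s\|_1$. Here $\Sq_m$ is the square function of Section \ref{Pro}, up to a dilation by $4$ and a splitting into boundedly many unit intervals. The set $S_{j+2}$ consists of those $(x,y)$ for which $(1+a)x-y$ lies in $E$ and within $C2^j$ of a member of $\T$ of length $2^j$. The set $S'_{j+2}$ is defined likewise. These sets are nested and satisfy (T1) with $C\al$, $C\be$. Use \eqref{sqmain} with $\delta\approx(\al\be)^4$ when $2^m\le(\al\be)^{-4}$, and \eqref{crude} otherwise.
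\end{proof}

From now on $\psi$ is the kernel in \eqref{AG}. Put $\kappa=\sum_{i>0}\psi_i-t^{-1}1_{|t|>1}$. Both $\psi$ and $\kappa$ have mean zero. Each is a sum over $l\ge0$ of mean zero functions supported in $[-2^l,2^l]$ with total variation $O(4^{-l})$. Hence
\[
|T_j|+\Big|\int F_x\kappa_j\Big|+\Big|\int F_x\kappa_{j-1}\Big|+\V[F_x1_{2^{j-1}<|t|\le2^j}]\lesssim\sum_{l\ge0}2^{-l}\s_{j+l}.
\]
It follows that
\begin{equation}\label{long}
\Big(\sum_{j\ge k(x)}|T_j|^\rho\Big)^{1/\rho}\lesssim\s,\qquad V_\T\lesssim\s+V^\rho_k\Big(\sum_{J\in\T,\ |J|\ge2^k}1_JT_J\Big).
\end{equation}

\subsection{The long variation}
We first compare sharp and smooth spatial cutoffs. Let $\phi$ be any Schwartz function with $\sum_n\phi(\cdot-n)=1$. For a forest $\mathcal R$, we have
\begin{equation}\label{cut}
e_j^{\mathcal R}:=\sum_{J\in\mathcal R,\,|J|=2^j}(1_J-\phi_J),\qquad|e_j^{\mathcal R}|\lesssim_N\sum_{J\in\mathcal R,\,|J|=2^j}\vartheta_J\tc_J^N,
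\end{equation}
where $(\vartheta_J)$ is Carleson with constant $O(1)$. Outside the union $\Omega_j$ of these $J$, the same bound holds for $\sum|\phi_J|$. Indeed, for a tree take $\vartheta_J=(1+\operatorname{dist}(J,\Omega_j^c)/|J|)^{-2}$. The sum of $\vartheta_J$ over $J\subset Q$ of length $2^j$ is at most $C$ times one plus the number of maximal omitted intervals in $Q$ of length at least $2^j$. These intervals are disjoint, which gives the Carleson property. By duality, $\|\sum_j|e^{\mathcal R}_j|\|_P\lesssim_P1$ for forests in $I_0$.

\begin{lemma}\label{clock}
Let $0<\theta<\frac12$ and $|f|,|g|\le1$. There are weights $w(J)>0$, $J\subset I_0$, with $\sum w(J)|J|\lesssim1$ and the following property. Let $\Lambda\ge1$ and
\[
\tau(J):=\sum_{J\subseteq J'\subseteq I_0}w(J'),\qquad\mathcal G:=\{J:\tau(J)\le\Lambda\}.
\]
If $\mathcal R\subset\mathcal G$ is a tree with top $Q$ and $\sum_{J\in\mathcal R}w(J)1_J\le\ell\le\Lambda$, then for $P<1/\theta$
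\[
\Big\|\sum_{J\in\mathcal R}1_JT_J\Big\|_P\lesssim(\Lambda\ell)^{\frac{1-\theta}2}|Q|^{1/P}.
\]
\end{lemma}

\begin{proof}
It suffices to treat one piece of $\psi$ and add the resulting weights. Assign levels $\sigma\lesssim1$ jointly for $f,g$. Call a tile \emph{central} if it is not $h$-lacunary in its tent. Central tiles are lacunary for both $f$ and $g$. Thus, at level $\sigma$,
\[
\sum|J|(f_\pi g_\pi)^2\lesssim\sigma^2,\qquad\sum_{\rm central}|J|f_\pi g_\pi\lesssim1 .
\]
Let $n_\sigma(J)$ be the number of level $\sigma$ tents with top $J$. Define
\[
w(J):=|J|+(b^0_J)^2+\sum_\sigma\sigma^\theta\Big(\sigma^{-2}\sum(f_\pi g_\pi)^2+\sum_{\rm central}f_\pi g_\pi+\sigma^2n_\sigma(J)\Big).
\]
The inner sums run over the level $\sigma$ tiles with interval $J$, and $b^0_J$ is taken with exponent $1/\theta$. By Lemma \ref{shift}, $\sum w(J)|J|\lesssim1$.

It is enough to bound the pairing with $|h|\le1_H$, $H\subset Q$, by $(\Lambda\ell)^{\frac{1-\theta}2}|H|^{1-\theta}|Q|^\theta$. Replace $1_J$ by $\phi_J$, where $\phi$ has spectrum in $[-\ep_0,\ep_0]$. By \eqref{HY} and \eqref{cut}, the error is $\lesssim\ell^{1/2}\int_Q(M1_H)^{1-\theta}$, which is acceptable. By \eqref{pt} it remains to estimate $\sum_{J\in\mathcal R}\sum_\eta|J|f_\pi g_\pi h_\pi$.

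Consider the $J\in\mathcal R$ with $\inf_JM1_H\approx d$, where $d\gtrsim|H|/|Q|$ is dyadic. The maximal ones, $Q'$, have total length $\lesssim|H|/d$. Inside each $Q'$, assign $h$-levels $\sigma'\lesssim d$. The tiles with levels $(\sigma,\sigma')$ obey two bounds.
\begin{itemize}
\item Summing over the $h$-tents gives $\sigma^2\sigma'\cdot\sigma'^{-2}d\,|Q'|$.
\item The central tiles give $\sigma'\sigma^{-\theta}\ell|Q'|$. The level $\sigma$ tops in $\mathcal G$ overlap at most $\Lambda\sigma^{-2-\theta}$ times. So, by Cauchy--Schwarz, the other tiles give
\[
(\sigma^{2-\theta}\ell|Q'|)^{1/2}(\sigma'^2\Lambda\sigma^{-2-\theta}|Q'|)^{1/2}.
\]
The total is $\lesssim\sigma'\sigma^{-\theta}(\Lambda\ell)^{1/2}|Q'|$.
\end{itemize}
The geometric mean with weights $\theta$ and $1-\theta$ is $\lesssim\sigma^\theta\sigma'^{1-2\theta}d^\theta(\Lambda\ell)^{\frac{1-\theta}2}|Q'|$. Sum over $\sigma$, $\sigma'$, $Q'$ and $d$.
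\end{proof}

\begin{proof}[Proof of Proposition \ref{loc}]
\step{Step 1: Chaining.} Let $P\ge\rho$, and choose $\theta<1/P$ with $\frac{1-\theta}2>\frac1\rho$. Along a chain of intervals $J$, the intervals $(\tau(J)-w(J),\tau(J)]$ are consecutive. For $B$ obtained by repeatedly bisecting $(0,\Lambda]$, let $\mathcal R_B$ be the forest of those $J\in\T$ for which this interval lies in $B$. Put
\[
Y_B:=\sum_{J\in\mathcal R_B}1_JT_J,\qquad U_n:=\Big(\sum_{|B|=2^{-n}\Lambda}|Y_B|^\rho\Big)^{1/\rho}.
\]
A block of consecutive members of $\T\cap\mathcal G$ containing $x$ corresponds to an interval $(u,u']$. The sum over the block is the sum of $Y_B$ over the maximal $B\subset(u,u']$, plus terms $Y_B-Y_{B'}-Y_{B''}$. In the latter, $B',B''$ are the halves of a $B$ that meets $(u,u']$ but is not contained in it. Each generation occurs $O(1)$ times, and disjoint blocks use distinct terms. Hence, by \eqref{long} and Lemma \ref{clock},
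\begin{equation}\label{chain}
V_{\T\cap\mathcal G}\lesssim\s+\sum_{n\ge0}U_n,\qquad\|U_n\|_P\lesssim\Lambda2^{-cn}.
\end{equation}
The maximal intervals outside $\mathcal G$ have total length $\lesssim1/\Lambda$.

\step{Step 2: The $L^P$ bound.} Let $A<\infty$ be the supremum of $\|V_\T\|_P$ over $|f|,|g|\le1$ and trees of at most a given depth. Using \eqref{chain}, and rescaling on the maximal intervals outside $\mathcal G$, we get $A\le C\Lambda+(C/\Lambda)^{1/P}A$. A large constant $\Lambda$ gives $A\lesssim1$.

\step{Step 3: The $L^1$ bound.} Take $\Lambda=C(\al\be)^{-2}$. By Step 2, the intervals outside $\mathcal G$ contribute $O(\al\be)$. By \eqref{chain}, so do the $U_n$ with $n>C\log(2/\al\be)$.

For the other $n$, replace $1_J$ in $Y_B$ by the function $\phi_J$ of \eqref{AG}. By Khintchine's inequality and \eqref{AG}, the modified $U_n$ has $L^1(I_0)$ norm $\lesssim(\al\be)^{1-\ep}$. The error in $Y_B$ is $\sum_je_j^{\mathcal R_B}T_j$. Since $\int\tc_J^N|T_J|\lesssim\al\be|J|$ for $J\in\T$, the terms $j<k(x)$ contribute $O(\al\be)$ in total, by \eqref{cut} for $\T$.

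For the terms $j\ge k(x)$, note that $\sum_B|e_j^{\mathcal R_B}|\lesssim1$. Schur's test and \eqref{long} bound their $\ell^\rho_B$ norm by $C\,\s\,(1+\sup_B\sum_j|e_j^{\mathcal R_B}|)$. For any $P_1>2$ the last factor has $L^{P_1}$ norm $\lesssim2^{n/P_1}$, while $\|\s\|_{P_1'}\lesssim(\al\be)^{(1-\ep)(1-2/P_1)}$ by Lemma \ref{short}. Take $P_1$ large and sum in $n$.
\end{proof}

\section{Hybrid curves: the initial decomposition}\label{Dec}

We now prove (iii)$\Rightarrow$(ii) in Theorem \ref{main2}. Lines are covered by Theorem \ref{flat} and, for $a=0,-1$, by \cite{CJRW}. So assume that $\g$ is nonlinear.

\subsection{Regimes and models}
Let $1=\sum_j\chi_j$, where $\chi_j=\chi(2^{-j}\cdot)\ge0$ is smooth, even and supported in $2^{j-1}\le|t|\le2^{j+1}$. Fix a large $C_0$. The scales $|j|<C_0$ form the \emph{non-singular} term, treated in Section \ref{NSI}. Until then, $j$ runs over a finite interval $\J$ of integers contained in $(-\infty,-C_0]$ or in $[C_0,\infty)$, and $\chi_\J=\sum_{j\in\J}\chi_j$. According to the dominant terms of $\g$ at this end, we choose a model $\g_0$.
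\begin{itemize}
\item \textsf{Nonlinear regime:} the dominant term is $b[t]^\al$ with $\al\ne1$. Put $\g_0=0$.
\item \textsf{Degenerate regime:} $\g=-t+b[t]^\al+\cdots$. Put $\g_0=-t$.
\item \textsf{Hybrid regime:} $\g=at+b[t]^\al+\cdots$ with $a\ne0,-1$. If $\al\ne2$, put $\g_0=at$. If $\al=2$, the end is $t=0$, and we put
\begin{equation}\label{model}
\g_0(t):=\frac1\lambda\log(1+a-ae^{-\lambda t})=at+bt^2+O(t^3),\qquad\lambda:=-\frac{2b}{a(1+a)}.
\end{equation}
\end{itemize}
The function \eqref{model} is analytic and solves $\g_0''=-\lambda\g_0'(1+\g_0')$, so it is not a polynomial. In every case, using \eqref{par}, the difference $\g-\g_0$ has a nonzero dominant term $b'[t]^\nu$. Here $\nu>2$ in the case \eqref{model}, and $\nu=\al$ otherwise.

Put $k_j=\lfloor-\nu j\rfloor$. In the hybrid and degenerate regimes, $k_j+j\ge c|j|$. In the degenerate regime we assume $r>1$. In the other two, all exponents \eqref{exp} are allowed.

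Let $g_{j,m}=\Delta_{k_j+m}g$ and
\[
v_{j,m}:=g_{j,m}(x+\g(t))-1_{m\le0}\,g_{j,m}(x+\g_0(t)).
\]
For $|t|\approx2^j$ we have $|v_{j,m}|\lesssim\min(1,2^m)\,Mg_{j,m}(x+\g(t))$, and
\[
g(x+\g(t))=S_{k_j}g(x+\g_0(t))+\sum_{m\in\Z}v_{j,m}.
\]
In the hybrid and degenerate regimes, this splits $\chi_\J F_x$ into the \emph{low oscillatory} and \emph{oscillatory} terms
\begin{equation}\label{decH}
F^{LO}=\sum_j\chi_j(t)f(x-t)S_{k_j}g(x+\g_0(t)),\qquad F^{OS}=\sum_{m}\sum_j\chi_j(t)f(x-t)v_{j,m}.
\end{equation}
In the nonlinear regime we also put $u_{j,n}=\Delta_{n-j}f(x-t)-1_{n\le0}\Delta_{n-j}f(x)$, which obeys the analogous bound. Since $\V$ vanishes on even functions, it is then enough to treat
\begin{equation}\label{decN}
\begin{gathered}
F^{LO}=\sum_j\chi_j(t)\big(f(x-t)S_{k_j}g(x)+S_{-j}f(x)g(x+\g(t))\big),\\
F^{OS}=\sum_{m,n}\sum_j\chi_j(t)\,u_{j,n}v_{j,m}.
\end{gathered}
\end{equation}

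\subsection{Preparatives}
Let $A_j(f,g)(x)=2^{-j}\int_{|t|\approx2^j}|f(x-t)g(x+\g(t))|\,dt$.

\begin{lemma}\label{tame}
We have
\[
\Big\|\sum_jA_j(f_j,g_j)\Big\|_r\lesssim\|(f_j)\|_{L^p(\ell^2)}\|(g_j)\|_{L^q(\ell^2)}.
\]
In the hybrid and degenerate regimes the same holds with $\g_0$ in place of $\g$.
\end{lemma}

\begin{proof}
For $\g_0=-t$ this follows by duality. Otherwise, let $\ell_j$ be a dyadic number, monotone in $j$, comparable to the smallest distance between the points $x$, $x-t$, $x+\g(t)$. Restrict one of the two closest points to a dyadic interval $I$ of length $\ell_j$. Outside the degenerate regime we choose the point $x$. The three points then range over intervals $I_0,I_1,I_2\supset I$. The two closest lie in $CI$, and the third interval has length comparable to the largest distance.

Under the measure $|I|^{-1}2^{-j}dx\,dt$, any two of the points have joint density $\lesssim(|I_i||I_{i'}|)^{-1}$, by a change of variables. Interpolating these three bounds gives, for $s_i\ge1$ with $\sum1/s_i\le2$,
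\[
\int A_j(f_j,g_j)|h|\lesssim\int M_{s_0}h\,M_{s_1}f_j\,M_{s_2}g_j .
\]
If $r>1$, we can choose $s_0<r'$, $s_1<\min(2,p)$ and $s_2<\min(2,q)$, and apply the Fefferman--Stein inequality.

If $r\le1$, let $\mathbb E_j$ be the dyadic conditional expectation at scale $\ell_j$. The density bound gives $\mathbb E_jA_j(f_j,g_j)\lesssim Mf_j\,Mg_j$. We conclude by Burkholder's inequality $\|\sum z_j\|_r\lesssim\|\sum\mathbb E_jz_j\|_r$, valid for $z_j\ge0$ and $r\le1$ \cite[Theorem 20.1]{Bu}.
\end{proof}

Let $F_j$ be supported in $\operatorname{supp}\chi_j$. Write $w_j^\varphi=\int F_j(t)\varphi(2^{-j}t)\frac{dt}t$ and $w_j=w_j^1$. The usual splitting into long and short variations reads
\begin{equation}\label{ls}
\V\Big[\sum F_j\Big]\lesssim V^\rho_k\Big(\sum_{j\ge k}w_j\Big)+\Big(\sum_j\V[F_j]^2\Big)^{1/2}.
\end{equation}
Let $(\varphi_i)$ be an even smooth partition of unity on $\frac12\le|t|\le2$ into $O(1/\delta)$ pieces of width $\delta$. An annulus cuts $O(1)$ of these pieces. So, by H\"older's inequality, for $1<s\le2$,
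\begin{equation}\label{sub}
\V[F_j]\lesssim\sum_i|w_j^{\varphi_i}|+\delta^{1/s'}\Big(\int|F_j|^s\frac{dt}{|t|}\Big)^{1/s}.
\end{equation}

\begin{lemma}\label{decay}
Let $F_j$ be bilinear in $(f,g)$, with $|F_j|\lesssim\chi_j(t)f_j(x-t)g_j(x+\g(t))$. Assume that $\|(f_j)\|_{L^P(\ell^2)}\lesssim\|f\|_P$ and $\|(g_j)\|_{L^P(\ell^2)}\lesssim\|g\|_P$ for $1<P<\infty$. Suppose that, for some $\tau\le1$ and all smooth $\varphi$,
\begin{equation}\label{tau}
\sum_j\|w_j^\varphi\|_1\lesssim\tau\|\varphi\|_{C^N}\|f\|_2\|g\|_2 .
\end{equation}
Then $\|\V[\sum F_j]\|_r\lesssim\tau^c\|f\|_p\|g\|_q$. The same holds for $\g_0$ as in Lemma \ref{tame}.
\end{lemma}

\begin{proof}
Interpolation with Lemma \ref{tame} bounds $\sum_j|w_j^\varphi|$ in $L^r$ with constant $\tau^c\|\varphi\|_{C^N}$. For $s$ close to $1$, Lemma \ref{tame} applied to $f_j^s,g_j^s$ bounds the $\ell^s_j$ norm of the last term of \eqref{sub} with constant $\delta^{1/s'}$. Let $\delta$ be a small power of $\tau$, and use \eqref{ls}.
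\end{proof}

We also need the L\'epingle--Bourgain inequality. If $\mu>0$ and $w_j$ has spectrum in $|\xi|\approx A2^{-\mu j}$, then, uniformly in $A$,
\begin{equation}\label{Lep}
\Big\|V^\rho_k\Big(\sum_{j\ge k}w_j\Big)\Big\|_P\lesssim\|(w_j)\|_{L^P(\ell^2)},\qquad\tfrac12<P<\infty .
\end{equation}
Indeed, after splitting $j$ into residue classes, the partial sums are smooth frequency truncations of $\sum w_j$. Their variation is bounded on $L^P$ for $P>1$ \cite{JSW}. It is bounded from $H^P$ to $L^P$ for $\frac12<P\le1$ by vector-valued Calder\'on--Zygmund theory. Finally, $\|\sum w_j\|_{H^P}\lesssim\|(w_j)\|_{L^P(\ell^2)}$.

\section{The analysis of the oscillatory term}

\subsection{A smoothing inequality for all regimes}
Put
\[
\K_\Gamma:=(1+2\Gamma')\Gamma''^2-\Gamma'(1+\Gamma')\Gamma''' .
\]
This is the numerator of the curvature of the web $(x,\,x-t,\,x+\Gamma(t))$. It vanishes for lines and for \eqref{model}.

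\begin{proposition}\label{smooth}
Let $0<\theta\le\kappa\le\epsilon\le1$, and let $U=\pm[\frac14,4]$. Suppose that on $U$
\[
|\Gamma|\lesssim1,\quad|\Gamma'|\approx\epsilon,\quad|1+\Gamma'|\approx1,\quad|\Gamma''|\approx\kappa,\quad|\K_\Gamma|\approx\epsilon\theta,
\]
and that the derivatives of $\Gamma''$ and of $\K_\Gamma$ are $O(\kappa)$ and $O(\epsilon\theta)$, respectively. Let $\varphi$ be supported in $\pm[\frac12,2]$, and set
\[
B(g,h)(y):=\int h(y+t)\,g(y+t+\Gamma(t))\,\varphi(t)\,dt .
\]
If $g$ has spectrum in $|\eta|\approx\lambda\ge1/\theta$, then
\[
\|B(g,h)\|_2\lesssim(\lambda\theta)^{-1/7}\|\varphi\|_{C^N}\|g\|_2\|h\|_\infty .
\]
\end{proposition}

\begin{proof}
We may assume that $\lambda\theta$ is large and that $\eta>0$. We may also assume that $|h|\le1_I$ for a unit interval $I$. Indeed, near $I$ the function $g$ differs from a smooth frequency projection of $g1_{CI}$ by $O(\lambda^{-1}\inf_IMg)$, so the local estimates can be summed. Put $R=\lambda\kappa$. Up to a constant,
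\[
\hat B(-\xi)=\int\hat g(\eta)\hat h(-\xi-\eta)\,\mathfrak m(\xi,\eta)\,d\eta,\qquad\mathfrak m:=\int e^{i(\eta\Gamma(t)-\xi t)}\varphi(t)\,dt .
\]

\step{Step 1: The multiplier.} Let $t_c$ solve $\Gamma'(t_c)=\xi/\eta$. Take $\tilde\varphi$ supported inside $U$ and equal to $1$ near $\pm[\frac12,2]$. Put $\mathfrak m_0=\tilde\varphi(t_c)\mathfrak m$ and $\mathfrak m_1=\mathfrak m-\mathfrak m_0$, and let $B=B_0+B_1$ accordingly. Integration by parts gives $|\mathfrak m_1|\lesssim(R+|\xi-\eta\Gamma'(\pm1)|)^{-1}$. So, by Cauchy--Schwarz,
\begin{equation}\label{B1}
\|B_1(g,h)\|_2^2\lesssim R^{-1}\|g\|_2^2 .
\end{equation}
By stationary phase, $\mathfrak m_0=R^{-1/2}e^{i\Psi}\mathcal A(t_c,\eta/\lambda)$, where $\Psi=\eta\Gamma(t_c)-\xi t_c$ and $\mathcal A$ has bounded derivatives. From $\partial_\xi\Psi=-t_c$, $\partial_\xi t_c=1/(\eta\Gamma'')$ and $\partial_\eta t_c=-\Gamma'/(\eta\Gamma'')$ we get
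\begin{equation}\label{third}
\partial_\xi\partial_\eta(\partial_\xi-\partial_\eta)\Psi=\frac{\K_\Gamma(t_c)}{\eta^2\,\Gamma''(t_c)^3}.
\end{equation}
Each derivative of a smooth function of $(t_c,\eta/\lambda)$ gains a factor $R^{-1}$.

Put $\sigma=(\lambda\theta)^{-1/3}$, so that $\sigma R\ge1$. Write $g=\sum g_l$, cutting the spectrum into consecutive intervals of length $\sigma R/\epsilon$.

\step{Step 2: Distant frequencies.} Consider $\sum_{|l-l'|\ge2}\langle B_0(g_l,h),B_0(g_{l'},h)\rangle$. Call the two frequencies of $g$ by $\eta$ and $\eta+\tau$, and put $\zeta=\xi+\eta$. The sum becomes
\[
R^{-1}\int_{|\tau|\ge\sigma R/\epsilon}\iint G_\tau(\eta)H_\tau(\zeta)\,e^{i\Phi_\tau}\mathcal A_\tau\,d\eta\,d\zeta\,d\tau,\qquad\Phi_\tau=\Psi(\xi,\eta)-\Psi(\xi,\eta+\tau),
\]
where $|G_\tau|\le|\hat g(\eta)\hat g(\eta+\tau)|$ and $|H_\tau|=|\hat h(-\zeta)\hat h(-\zeta-\tau)|$. Since $|1+\Gamma'|\approx1$, the support of $\mathcal A_\tau$ is covered by squares of side $cR$, with boundedly many in each row and column.

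Rescale such a square to unit size. By \eqref{third}, the mixed derivative of $\Phi_\tau$ has size $\mu:=|\tau|\epsilon\theta/\kappa\ge\sigma\lambda\theta$, and its own derivatives are $O(\mu)$. Under these conditions the operator van der Corput lemma \cite{PS} gives the $L^2$ operator bound $O(\mu^{-1/2})$. Hence the sum is
\[
\lesssim(\sigma\lambda\theta)^{-1/2}\int\|G_\tau\|_2\|H_\tau\|_2\,d\tau\lesssim\sigma\|g\|_2^2 .
\]

\step{Step 3: Nearby frequencies.} Write $g_l=e^{i\eta_l\cdot}u$, where $u$ has spectrum in $|\eta|\le\sigma R/\epsilon$. Then $B(g_l,h)=\int h(x)e^{i\eta_lx}b_x\,dx$, where
\[
b_x(y)=e^{i\eta_l\Gamma(x-y)}u_x(y),\qquad u_x(y)=u(x+\Gamma(x-y))\varphi(x-y).
\]
The function $n(x)=\|u_x\|_2+(\sigma R)^{-1}\|u_x'\|_2$ satisfies $\|n\|_2\lesssim\|g_l\|_2$. The phase in $\langle b_x,b_{x'}\rangle$ has first derivative $\approx R|x-x'|$ and second derivative $O(R|x-x'|)$. One integration by parts gives
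\[
|\langle b_x,b_{x'}\rangle|\lesssim\min(1,\sigma/|x-x'|)\,n(x)n(x').
\]
Thus $\|B(g_l,h)\|_2^2\lesssim\sigma\log(1/\sigma)\|g_l\|_2^2$. By \eqref{B1} the same holds for $B_0$, which takes care of the terms $|l-l'|\le1$.
\end{proof}

We apply the proposition at scale $2^j$, for each sign of $t$. Put $e_j=2^{-|(\al-1)j|}$. For $\Gamma=|t|^\al$ we have $\Gamma''^2-\Gamma'\Gamma'''=\al^2(\al-1)|t|^{2\al-4}\neq0$.
\begin{itemize}
\item \textsf{Hybrid regime.} Take $\Gamma=2^{-j}\g(2^j\cdot)$. Since $\K_{\g_0}=0$, the dominant term of $\K_\g$ is $-a(1+a)(\g-\g_0)'''$. As $\nu\ne1,2$, we have $(\epsilon,\kappa,\theta)=(1,e_j,2^{(\nu-1)j})$.
\item \textsf{Nonlinear regime.} If $|\g|\ll|t|$, take the same $\Gamma$. If $|\g|\gg|t|$, exchange $f$ and $g$ and use $-2^{-\al j}\g(t)$ as the parameter; then $\Gamma$ has dominant exponent $1/\al$. In both cases $\epsilon=\kappa=\theta=e_j$.
\item \textsf{Degenerate regime.} Take $\Gamma(t)=-t+2^{-j}\g(-2^jt)$, with $f$ in the role of $h$. Again $\epsilon=\kappa=\theta=e_j$.
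\end{itemize}
Let $m\ge1$, and suppose that $f$ has spectrum in $|\xi|\approx2^{k_j+m}|\g'(2^j)|$. For $F_j=\chi_jf(x-t)g_{j,m}(x+\g(t))$ we have $\lambda\theta\approx2^m$ in all cases. Therefore
\begin{align}
\|w_j^\varphi\|_1&\lesssim2^{-m/7}\|\varphi\|_{C^N}\|f\|_2\|g_{j,m}\|_2&&\text{(hybrid, nonlinear)},\label{S1}\\
\|w_j^\varphi\|_2&\lesssim2^{-m/7}\|\varphi\|_{C^N}\|f\|_\infty\|g_{j,m}\|_2&&\text{(degenerate)}.\label{S2}
\end{align}

\subsection{The non-stationary components}
Suppose that Littlewood--Paley cutoffs force $2^j|\xi|$ and $2^j|\eta\g'(2^j)|$ to differ by a large factor, with the larger of them at least $R\ge1$. In these rescaled variables, the multiplier of $w_j^\varphi$ and its derivatives decay rapidly, by integration by parts. Its inverse Fourier transform thus has $L^1(\R^2)$ norm $O(R^{-1}\|\varphi\|_{C^N})$. Hence
\begin{equation}\label{NS}
\|w_j^\varphi\|_1\lesssim R^{-1}\|\varphi\|_{C^N}\|f\|_2\|g\|_2 .
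\end{equation}
This remains true if the smaller term of the phase is absent.

Put $\tilde\Delta_k=\sum_{|l-k|\le C}\Delta_l$. In the hybrid and degenerate regimes, \eqref{NS} and Lemma \ref{decay} for a single $j$ give
\begin{equation}\label{NS2}
\big\|\V\big[\chi_j\,(f-\tilde\Delta_kf)(x-t)\,\Delta_kg(x+\g(t))\big]\big\|_r\lesssim\min(1,2^{-c(k+j)})\|f\|_p\|g\|_q,
\end{equation}
and the same holds with $\g_0$.

\subsection{Summation}
We now show that $\|\V[F^{OS}]\|_r\lesssim\|f\|_p\|g\|_q$. Normalize $\|f\|_p=\|g\|_q=1$.

\step{The nonlinear regime.} For fixed $(m,n)$, the pointwise bounds give \eqref{tau} with $\tau=\min(1,2^m)\min(1,2^n)$. If $\max(m,n)$ is large, we may also take $\tau=2^{-c\max(m,n)}$: use \eqref{S1} when $|m-n|\le C$, and \eqref{NS} otherwise. Thus \eqref{tau} holds with $\tau=2^{-c(|m|+|n|)}$, and the bounds of Lemma \ref{decay} are summable.

\step{The hybrid regime.} In the term $(j,m)$, replace $f$ by $f_{j,m}=\tilde\Delta_{k_j+m}f$. By \eqref{NS2} and Lemma \ref{tame}, the error is $\lesssim\min(2^m,2^{-c(m+k_j+j)})$. This decays exponentially in $|m|+|j|$. After the replacement, \eqref{tau} holds with $\tau=2^m$ for $m\le0$, and with $\tau=2^{-m/7}$ for $m\geq1$ by \eqref{S1}. Apply Lemma \ref{decay}.

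\step{The degenerate regime.} The same argument leaves only the terms
\[
F_j=\chi_j(t)f_{j,m}(x-t)\,g_{j,m}(x+\g(t)),\qquad m\ge1 .
\]
Interpolating \eqref{S2} with the trivial $L^2\times L^\infty\to L^2$ bound gives a decaying $L^4\times L^4\to L^2$ bound. We sum its squares in $j$, using $\sum\|\Delta_kf\|_4^4\lesssim\|f\|_4^4$, and interpolate with Lemma \ref{tame}. This gives
\[
\|(w_j^\varphi)\|_{L^r(\ell^2)}\lesssim2^{-cm}\|\varphi\|_{C^N}.
\]
By \eqref{sub}, the short variation is $O(2^{-cm})$. For the long variation, put $\be(t)=t+\g(t)$ and write
\[
w_j(x)=\int f_{j,m}(y)\,g_{j,m}(y+\be(x-y))\,\frac{\chi_j(x-y)}{x-y}\,dy .
\]
Differentiation gives $|w_j'|\lesssim2^{m-j}A_j(f_{j,m},Mg_{j,m})$. By \eqref{Lep}, the terms $\Delta_{l-j}w_j$, $l\geq1$, contribute $\lesssim\min(2^{-cm},2^{m-l})$. In $S_{-j}w_j$, for fixed $y$, we integrate $g_{j,m}(y+\be(t))$ against a smooth bump in $t$ at scale $2^j$. Integration by parts gives
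\[
|S_{-j}w_j|\lesssim2^{-m}\,\omega_j*(|f_{j,m}|Mg_{j,m}),\qquad\omega_j(x)=2^{-j}(1+2^{-j}|x|)^{-2}.
\]
Since $r>1$, duality shows that $\|\sum_j|S_{-j}w_j|\|_r\lesssim2^{-m}$. Now sum in $l$ and $m$.

\section{The analysis of the low oscillatory term}

\subsection{The hybrid regime}
We first check that the model obeys
\begin{equation}\label{mod}
\big\|\V[\chi_\J f(x-t)g(x+\g_0(t))]\big\|_r\lesssim\|f\|_p\|g\|_q .
\end{equation}
For $\g_0=at$ this follows from Theorem \ref{flat}, since $\chi_\J$ is an average of indicators of annuli. For \eqref{model} we may localize $x$ to $[0,1]$ and $t$ to a small interval about $0$. Put
\[
X(x)=e^{\lambda x}/\lambda,\qquad\phi(t)=(1-e^{-\lambda t})/\lambda,\qquad u=e^{\lambda x}\phi(t).
\]
Then $X(x-t)=X(x)-u$ and $X(x+\g_0(t))=X(x)+au$. So Theorem \ref{flat} controls the variation for the kernel $\phi'/\phi=1/t+O(1)$, with the intervals $(-\ep',\ep)$ removed. Here $\phi(-\ep')=-\phi(\ep)$, so that $\ep'=\ep+O(\ep^2)$.

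The $O(1)$ term contributes $\sum_j2^jA_j(f,g)$. For $\ep\approx2^j$, the integral between $-\ep'$ and $-\ep$ has total variation $\lesssim A_j(f,g)$ and supremum $\lesssim2^{j/s'}A_j(|f|^s,|g|^s)^{1/s}$. Its $\rho$-variation is therefore $\lesssim2^{cj}A_j(|f|^s,|g|^s)^{1/s}$. By Lemma \ref{tame} with $s$ close to $1$, both errors are summable over $j<0$. This proves \eqref{mod}.

Write $y=x-t$ and $z=x+\g_0(t)$. By \eqref{decH},
\[
F^{LO}=\chi_\J f(y)g(z)-\sum_j\sum_{k>k_j}\chi_j(t)f(y)\Delta_kg(z).
\]
By \eqref{NS2} we may replace $f$ by $\tilde\Delta_kf$ in the double sum. Let $R_k\approx2^{-k/\nu}$ be dyadic. Since $|y-z|\approx|t|$, the bounded functions
\[
\sum_{j\in\J:\ k_j<k}\chi_j(t)\qquad\text{and}\qquad\chi_\J(t)\Big(1-\sum_{|I|=R_k}1_I(y)1_{3I}(z)\Big)
\]
agree unless $|t|\approx R_k$. By Lemma \ref{tame} we may replace the first by the second.

Two diagonal sums $\chi_\J\sum_if_i(y)g_i(z)$ remain. In them, $(f_i,g_i)$ runs over $(\tilde\Delta_kf,\Delta_kg)$ and over $(1_I\tilde\Delta_kf,1_{3I}\Delta_kg)$, respectively. With independent random signs $\epsilon_i$,
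\[
\sum_if_i(y)g_i(z)=\mathbb E\Big(\sum_i\epsilon_if_i\Big)(y)\Big(\sum_i\epsilon_ig_i\Big)(z).
\]
For seminorms of quadratic polynomials in random signs, all moments are comparable \cite[Chapter 3]{PG}. Thus $\mathbb E\V\lesssim(\mathbb E\V^r)^{1/r}$ at each $x$. By \eqref{mod} and Khintchine's inequality, each diagonal sum contributes
\[
\lesssim\|(f_i)\|_{L^p(\ell^2)}\|(g_i)\|_{L^q(\ell^2)}\lesssim\|f\|_p\|g\|_q .
\]

\subsection{The nonlinear and degenerate regimes}
We need an anisotropic version of the variational paraproduct estimate of \cite{DMT}.

\begin{lemma}\label{para}
Let $\mu\ne\nu$ be positive, let $w_j$ have spectrum in $|\xi|\approx A2^{-\mu j}$, and put $b_j=S_{\lfloor-\nu j\rfloor}g$. For all exponents \eqref{exp}, uniformly in $A$,
\[
\Big\|V_k^\rho\Big(\sum_{j\ge k}w_jb_j\Big)\Big\|_r\lesssim\|(w_j)\|_{L^p(\ell^2)}\|g\|_q .
\]
\end{lemma}

\begin{proof}
Apart from $O(1)$ indices, $j$ lies in a half-line where $2^{-\nu j}\ll A2^{-\mu j}$ or in one where $2^{-\nu j}\gg A2^{-\mu j}$. On the first, apply \eqref{Lep} to $w_jb_j$ and use $|b_j|\lesssim Mg$. On the second, put $W_j=\sum_{i\ge j}w_i$ and write
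\[
w_jb_j=(W_jb_j-W_{j+1}b_{j+1})-W_{j+1}(b_j-b_{j+1}).
\]
The last product has spectrum in $|\xi|\approx2^{-\nu j}$, so \eqref{Lep} applies to it. Finally, $V^\rho(Wb)\le V^\rho(W)\sup|b|+\sup|W|\,V^\rho(b)$, and \eqref{Lep} controls both variations.
\end{proof}

Let $\Gamma(t)=-t$ and $\mu=1$, or, in the nonlinear regime, $\Gamma=\g$ and $\mu=\al$. If $u$ has spectrum in $|\xi|\approx2^{l-\mu j}$, then for $1<s\le2$
\begin{equation}\label{lin}
\V[\chi_j(t)\,u(x+\Gamma(t))]\lesssim2^{-c|l|}M_su(x).
\end{equation}
For $l\le0$ this follows by subtracting $u(x)$. For $l>0$ it follows from \eqref{sub}, because $|w_j^\varphi|\lesssim2^{-l}\|\varphi\|_{C^N}Mu(x)$.

In the nonlinear regime, insert $f=\sum_l\Delta_{l-j}f$ in the first term of $F^{LO}$ in \eqref{decN}, and apply \eqref{ls} for each $l$. The short variation is $O(2^{-c|l|})$ by \eqref{lin} and the Fefferman--Stein inequality. So is the long variation, by \eqref{lin} and Lemma \ref{para}. The second term of $F^{LO}$ is treated in the same way, with $f$ and $g$ exchanged.

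In the degenerate regime, $F^{LO}=\sum_j\chi_j(t)U_j(x-t)$ with $U_j=fS_{k_j}g$. By \eqref{ls}, \eqref{Lep} and \eqref{lin},
\[
\|\V[F^{LO}]\|_r\lesssim\sup_l\|(\Delta_{l-j}U_j)_j\|_{L^r(\ell^2)}.
\]
Test against $(h_j)\in L^{r'}(\ell^2)$. By Lemma \ref{para}, the pairing is at most
\[
\|f\|_p\Big\|\sum_j\Delta_{l-j}h_j\,S_{k_j}g\Big\|_{p'}\lesssim\|f\|_p\|g\|_q\|(h_j)\|_{L^{r'}(\ell^2)} .
\]
This completes the treatment of the two ends of $\g$.

\section{The analysis of the non-singular term}\label{NSI}

It remains to bound $\int_U|F_x(t)|\,dt$ for a compact set $U\subset\R\setminus\{0\}$. For $r\ge1$ this follows from Minkowski's inequality. So let $r<1$, $f,g\ge0$ and $\|f\|_p=\|g\|_q=1$. Away from the zeros of $1+\g'$, the average in $x$ over a unit interval $I$ is $\lesssim\inf_IMf\,Mg$, and Jensen's inequality applies.

Near a zero of order $1\le n\le\varkappa$, translations reduce us to $\sum_{s\ge0}Z_s$, where
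\[
Z_s(x)=\int_{|t|\approx2^{-s}}f(x-t)\,g(x-t+\be(t))\,dt,\qquad\be(0)=0,\quad|\be'(t)|\approx|t|^n .
\]
Let $I,J$ denote dyadic intervals with $|I|=2^{-s}$ and $|J|=|I|^{n+1}$. Put $u_J=|J|\inf_J((Mf)^p+(Mg)^q)$. A change of variables gives
\[
\int_IZ_s\lesssim|I|\sum_{J\subset CI}|J|\langle f\rangle_J\langle g\rangle_{CJ}\lesssim|I||J|^{1-\frac1r}\sum_{J\subset CI}u_J^{1/r}.
\]
Since $r\ge\frac n{n+1}$, we have $|I||J|^{r-1}\le1$. By Jensen's inequality and duality,
\[
\sum_s\|Z_s\|_r^r\lesssim\sum_I\Big(\sum_{J\subset I}u_J^{1/r}\Big)^r=\sum_Jd_Ju_J,\qquad\text{where}\quad\sum_{J\subset I}d_J^{1/(1-r)}\le1 .
\]
For a dyadic $Q$ with $|Q|\ge|J|$, the average of $d_J$ over the $J\subset Q$ of one length is at most $(|J|/|Q|)^{1-r}+2^{-sn(1-r)}$. Hence $(d_J)$ is Carleson, and
\[
\sum d_Ju_J\lesssim\|Mf\|_p^p+\|Mg\|_q^q\lesssim1 .
\]
This proves (iii)$\Rightarrow$(ii) in Theorem \ref{main2}. The implication (ii)$\Rightarrow$(i) is clear.

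\section{Epilogue: sharpness and a one-sided resonance}

\subsection{Necessity of the range}
We prove (i)$\Rightarrow$(iii). Let $\phi\ge0$ be smooth, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Take $f=\phi(\cdot/\delta)$ and $g=\phi((\cdot-z_0)/2\delta)$, so that $\|f\|_p\|g\|_q\approx\delta^{1/r}$.

Suppose that $1+\g'$ has a zero of order $\varkappa$ at $t_0\neq0$. As in \cite{LX}, take $z_0=t_0+\g(t_0)$. Then $|H_\g(f,g)|\gtrsim\delta$ for $|x-t_0|\le c\delta^{1/(\varkappa+1)}$. Letting $\delta\to0$ gives $r\ge\frac\varkappa{\varkappa+1}$.

If $\g$ is degenerate, take $z_0=0$. Given $N$, choose $\delta$ so that $|t+\g(t)|\le\delta$ on $[\delta,2N\delta]$. Then $H_\g(f,g)(x)\gtrsim\delta/x$ for $3\delta\le x\le N\delta$. Letting $N\to\infty$ rules out $r\le1$. This completes the proof of Theorem \ref{main2}.

\subsection{The odd parabola}
Let $\g=at+bt|t|$ with $ab(1+a)\ne0$, and let $\lambda,\g_0$ be as in \eqref{model}. Put $D=e^{\lambda\g}-e^{\lambda\g_0}$. For small $t>0$ we have $D(t)=O(t^3)$. For small $t<0$ we have $D(t)=-2b\lambda t^2+O(|t|^3)$. For small $\delta>0$ take
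\[
f(y)=\phi(y/\delta)\,e^{ia\delta^{-3}e^{\lambda y}},\qquad g(z)=\phi(z/\delta)\,e^{i\delta^{-3}e^{\lambda z}} .
\]
Up to a unimodular factor independent of $t$,
\[
F_x(t)=e^{i\delta^{-3}e^{\lambda x}D(t)}\,\phi\Big(\frac{x-t}\delta\Big)\,\phi\Big(\frac{x+\g(t)}\delta\Big).
\]
Let $|x|\le c\delta$. The region $|t|\le\delta^{3/2}$ contributes $O(1)$ to $H_\g(f,g)(x)$, because $|D(t)|\lesssim t^2$. The region $t<-\delta^{3/2}$ contributes $O(1)$, by integration by parts. On $t>\delta^{3/2}$ the phase is $O((t/\delta)^3)$, so this region contributes $\frac12\log\frac1\delta+O(1)$. Hence
\[
\|H_\g(f,g)\|_r\gtrsim\log(1/\delta)\,\|f\|_p\|g\|_q
\]
for all exponents \eqref{exp}.

\begin{proof}[Proof of Theorem \ref{main1}]
We have just treated (b). In all other cases \eqref{par} holds. The curve is degenerate exactly when $a=-1$, and otherwise $\varkappa\le1$. Since \eqref{exp} gives $r>\frac12$, Theorem \ref{main2} yields the stated alternative. A dilation reduces $b$ to $0$ or $\pm1$ without changing the operator norm, so the constant is independent of $b$.
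\end{proof}

\end{document}
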